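\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{\bf Partial regularity for stationary polyharmonic maps of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stationary extrinsic polyharmonic maps of order $m\ge2$ from a domain of $\R^n$, $n>2m$, into an arbitrary closed manifold. We prove that they are smooth outside a closed set of zero $(n-2m)$-dimensional Hausdorff measure. The main tool is a monotonicity formula with an error term, which we derive in Fowler variables. We also show that an error term cannot be avoided: for every $m\ge3$ and all large $n$ there are stationary maps that spiral around an isolated singularity. For $m=3$ this happens as soon as $n\ge31$.
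\end{abstract}

\section{Introduction and Main results}

This paper is concerned with the regularity of weak solutions of the polyharmonic map system
\begin{equation}\label{PM}
(-\Delta)^m u\perp T_uN\qquad\text{in }\Omega\subset\R^n,
\end{equation}
where $\Omega$ is open, $n>2m$, and $N\subset\R^L$ is a smooth compact submanifold without boundary. A map $u\in W^{m,2}(\Omega,N)$ is called \emph{weakly polyharmonic} if
\begin{equation}\label{weak}
\int\nabla^mu\cdot\nabla^m\Phi=0
\end{equation}
for all compactly supported $\Phi\in W^{m,2}\cap L^\infty$ with $\Phi\in T_uN$ a.e. It is called \emph{stationary} if, in addition,
\begin{equation}\label{stat}
\frac{d}{ds}\Big|_{s=0}\int\big|\nabla^m[u(y+sX(y))]\big|^2dy=0\qquad\text{for all }X\in C_c^\infty(\Omega,\R^n).
\end{equation}
Thus we use the extrinsic energy $\int|\nabla^mu|^2$. The energies $\int|\Delta^{m/2}u|^2$ ($m$ even) and $\int|\nabla\Delta^{(m-1)/2}u|^2$ ($m$ odd) lead to the same notions.

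\medskip

Let us start with the classical cases of harmonic maps ($m=1$) and biharmonic maps ($m=2$). Rivi\`ere \cite{Ri} showed that a weakly harmonic map may be discontinuous everywhere. Stationarity rules this out. The following theorem is due to Evans \cite{Ev} (spheres) and Bethuel \cite{Be} for $m=1$, and to Chang, Wang and Yang \cite{CWY} (spheres) and C. Wang \cite{Wa} for $m=2$. See also \cite{An,St}.

\medskip
\noindent{\bf Theorem A} \cite{Be,CWY,Ev,Wa} {\it Let $m\in\{1,2\}$ and $n>2m$. Every stationary map is smooth outside a relatively closed set $\Sigma$ with $\mathcal H^{n-2m}(\Sigma)=0$.}
\medskip

A basic question is {\it whether Theorem A holds for $m\ge3$}. In the critical dimension $n=2m$, weakly polyharmonic maps are smooth by Gastel and Scheven \cite{GS}; see also \cite{GSZ}. For $n>2m$, Angelsberg and Pumberger \cite{AP} proved regularity assuming higher integrability and smallness of a Morrey norm. Gastel \cite{Ga} proved partial regularity of local minimizers when $\pi_1(N)=\dots=\pi_{2m-1}(N)=0$.

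The obstacle for stationary maps is the lack of a monotonicity formula, which is what carries small energy from one scale to all smaller ones. For $m=3$, Blatt \cite{Bl} found such a formula when $7\le n\le20$ and applied it to partial regularity. Luo, Wei and Zou \cite{LWZ} extended the range to $7\le n\le30$. To our knowledge, the question has remained open for general $m$ and $n$, even when $N$ is a sphere.

\medskip

Our first result answers it for all orders, dimensions and targets. Denote
$$
E(x,r):=\sum_{k=1}^m r^{2k-n}\int_{B_r(x)}|\nabla^ku|^2 .
$$

\begin{theorem}\label{T1}
Let $m\ge2$, $n>2m$, and let $u\in W^{m,2}(\Omega,N)$ be stationary.
\begin{itemize}
\item[(1)] There is $\eps_0=\eps_0(n,m,N)>0$ such that, if $B_{2r}(x)\subset\Omega$ and $E(x,2r)\le\eps_0$, then $u$ is smooth in $B_r(x)$.
\item[(2)] The map $u$ is smooth outside a relatively closed set $\Sigma\subset\Omega$ with $\mathcal H^{n-2m}(\Sigma)=0$.
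\end{itemize}
\end{theorem}

\begin{remark}
Local minimizers are stationary. Hence Theorem \ref{T1} also removes the topological hypothesis from the theorem of Gastel.
\end{remark}

Our second result shows that the classical route to Theorem \ref{T1} is closed.

\begin{theorem}\label{T2}
For every $m\ge3$ there is $n_0(m)$ such that, for each $n\ge n_0(m)$ and a suitable $\xi>0$,
\begin{equation}\label{spiral}
u(y)=\big(\cos(\xi\ln|y|),\ \sin(\xi\ln|y|)\big)
\end{equation}
is a stationary map in $W^{m,2}_{loc}(\R^n,\mathbb S^1)$. One can take $n_0(3)=31$.
\end{theorem}

\begin{remark}
For the map \eqref{spiral}, every scale invariant energy on $B_r$ is periodic in $\ln r$, although $\partial_ru$ never vanishes. So there is no monotonicity formula whose derivative controls $\partial_ru$. In particular, the bound $n\le30$ in \cite{LWZ} is optimal.
\end{remark}

We start from the idea used by Yang and Zou \cite{YZ} for a coupled Lane--Emden type system. In Fowler variables their system becomes autonomous with a damping term $\tau w'$, and the monotonicity formula is the energy identity $\Psi'=-\tau|w'|^2$. For \eqref{PM} the number $\tau$ becomes an operator $\cA$ of order $2m-2$ on the cylinder. Its symbol can change sign, and this produces the spirals \eqref{spiral}. However, it is always positive at frequency zero and at high frequencies. On the remaining frequencies the polyharmonic operator is invertible. This gives a monotonicity formula whose error measures how far $\Delta^mu$ is, at each scale, from a constant vector times $|\nabla^mu|^2$.

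To control the error, we show that in a suitable moving frame $\Delta^mu$ is a measure, up to remainders that can be summed over all scales. Its density with respect to an energy measure is square integrable, so the error becomes a sum of martingale differences. Moving frames were introduced in this subject by H\'elein \cite{He}. We build ours one frequency at a time, following the idea of Tao \cite{Ta} for wave maps. The error term is modelled on the $\alpha$-numbers of Tolsa \cite{To}.

\medskip

Sect. 2 contains the monotonicity formula. In Sect. 3 we construct the frame and estimate the error. Both theorems are proved in Sect. 4. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, $m$ and $N$. We use freely three standard consequences of the Gagliardo--Nirenberg inequality: $\nabla^ku\in L^{2m/k}_{loc}$ for $1\le k\le m$; $W^{m,2}\cap L^\infty$ is an algebra; and $\|F(u)-F(z)\|_{W^{m,2}(B_1)}\le C_F\|u-z\|_{W^{m,2}(B_1)}$ for smooth $F$ and $z\in N$.

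\section{Monotonicity formula}

From now on $m\ge2$, $d:=n-2m>0$ and $e:=|\nabla^mu|^2$. We write $E=\theta+\lambda$, where
$$
\theta(x,r):=r^{-d}\int_{B_r(x)}e,\qquad \lambda(x,r):=\sum_{k=1}^{m-1}r^{2k-n}\int_{B_r(x)}|\nabla^ku|^2 .
$$
Let $T(\psi):=\int u\,\Delta^m\psi$, and define
$$
g(x,r):=\sup_\psi r^{-d}|T(\psi)|,\qquad
\beta(x,r):=\min_{\kappa\in\R^L}\sup_\psi r^{-d}\Big|T(\psi)-\kappa\int e\psi\Big| .
$$
The suprema are over $\psi\in C_c^\infty(B_r(x))$ with $\sum_{k=0}^{2m}r^k\|\nabla^k\psi\|_\infty\le1$. Note that $\beta^2\le g^2\le C\lambda$.

For $\psi\in C_c^\infty(\R^n)$ put $\psi^*:=d\psi+y\cdot\nabla\psi$, and for $w\in W^{m,2}_{loc}$ put
\begin{equation}\label{S}
S_\psi(w):=\int\Big(\frac12\psi^*|\nabla^mw|^2-\nabla^mw\cdot[\nabla^m,\psi](y\cdot\nabla w)\Big).
\end{equation}
Here $[\nabla^m,\psi]f=\nabla^m(\psi f)-\psi\nabla^mf$ contains at most $m-1$ derivatives of $f$. If $w$ is smooth, the identity $\nabla^m(y\cdot\nabla w)=y\cdot\nabla\nabla^mw+m\nabla^mw$ gives
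\begin{equation}\label{S2}
S_\psi(w)=-\int\nabla^mw\cdot\nabla^m(\psi\,y\cdot\nabla w).
\end{equation}
By approximation, $-2S_\psi(u)$ is the derivative in \eqref{stat} for $X=\psi y$. Hence $S_\psi(u)=0$ if $u$ is stationary and $\psi\in C_c^\infty(\Omega)$.

We now pass to the Fowler variables $t=\ln|y|$, $\omega=y/|y|$. Then $(-\Delta)^m=|y|^{-2m}\cL$, where
$$
\cL=\prod_{j=0}^{m-1}\big[-(\partial_t-2j)(\partial_t-2j+n-2)-\Delta_\omega\big]=:\cL_0-\cA\,\partial_t ,
$$
and $\cL_0$, $\cA$ are real polynomials in $\partial_t^2$ and $\Delta_\omega$. On $\exp(i\xi t)$ times a spherical harmonic of degree $l$, the operator $\cL$ is multiplication by
\begin{equation}\label{symbol}
\cL(\xi,l)=\prod_{j=0}^{m-1}(l+2j-i\xi)(l+n-2-2j+i\xi).
\end{equation}
This vanishes only at $(\xi,l)=(0,0)$. It also gives
\begin{equation}\label{A0}
\cA(\xi,0)={\rm Re}\Big[\prod_{j=1}^{m-1}(2j-i\xi)\prod_{j=0}^{m-1}(n-2-2j+i\xi)\Big],
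\end{equation}
so $\cA(0,0)>0$. Since $\sum_{j=0}^{m-1}(n-2-4j)=md$, the principal part of $\cA$ is $md(-\partial_t^2-\Delta_\omega)^{m-1}$.

\begin{lemma}\label{L21}
There are finitely many functions $\psi_i\in C_c^\infty(\{\frac12<|y|<1\})$ with the following property. Let $w\in W^{m,2}_{loc}(\R^n)$, let $\nabla w$ have compact support in $\R^n\setminus\{0\}$, and let $\psi=|y|^{-d}$ near this support. Then, with $V=y\cdot\nabla w$ and $\psi_{i,r}=\psi_i(\cdot/r)$,
$$
S_\psi(w)\ge c\|V\|^2_{H^{m-1}(\R\times\mathbb S^{n-1})}-C\sum_i\int_0^\infty\Big|r^{-d}\int V\Delta^m\psi_{i,r}\Big|^2\frac{dr}r .
$$
\end{lemma}

\begin{proof}
We may assume that $w$ is smooth. By \eqref{S2},
$$
S_\psi(w)=-\iint\cL w\cdot\partial_tw\,dt\,d\omega=\iint\cA V\cdot V\,dt\,d\omega .
$$
Indeed, $\int\cL_0w\cdot\partial_tw\,d\omega$ is the $t$-derivative of a quantity that vanishes for large $|t|$, because $\cL_0$ has no constant term.

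Fix $0<c<\min\{md,\cA(0,0)\}$. The set $\mathcal K$ of all $(\xi,l)$ with
$$\cA(\xi,l)\le c\big(1+\xi^2+l(l+n-2)\big)^{m-1}$$
is compact and does not contain $(0,0)$. So $|\cL(\xi,l)|$ has a positive lower bound on $\mathcal K$. Choose $\zeta\in C_c^\infty((-\ln2,0))$ whose Fourier transform does not vanish for the values of $\xi$ occurring in $\mathcal K$. Let $\psi_i=|y|^{-d}\zeta(t)\mathcal Y_i(\omega)$, where $\mathcal Y_i$ runs through a real orthonormal basis of the spherical harmonics whose degree occurs in $\mathcal K$. Then
$$
r^{-d}\int V(-\Delta)^m\psi_{i,r}=\iint(\cL V)\,\zeta(t-\ln r)\,\mathcal Y_i(\omega)\,dt\,d\omega .
$$
By Plancherel's theorem, the last term in the lemma controls the squared $L^2$ norm of the part of $V$ with frequencies in $\mathcal K$. This proves the lemma.
\end{proof}

The next statement is our monotonicity formula. It says that $\theta$ cannot grow much as the radius decreases, unless the error $\beta$ accumulates.

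\begin{proposition}\label{P21}
There are $K>1$ and $\eta>0$ with the following property. Let $u$ be stationary in $B_R(x)$, $0<\rho<R$ and $\eps>0$. Assume that $\theta(x,R)=\eps$, $\theta(x,\rho)=K\eps$, and
$$
\eps\le\theta(x,r)\le K\eps,\qquad\lambda(x,r)\le\eta\eps\qquad\text{for }\rho\le r\le R.
$$
Then $\displaystyle\int_\rho^R\beta(x,r)^2\,\frac{dr}r\ge c\eps$.
\end{proposition}

\begin{proof}
We take $x=0$ and drop it from the notation. Assume $K\ge100^d$ and $K\eta\le1$. Since $r^d\theta(r)$ is nondecreasing, $R\ge100\rho$. The constants in Steps 1 and 2 do not depend on $K$ and $\eta$.

\medskip
{\it Step 1. Reduction to the cylinder.} Let $h$ be a smooth convex function with $h=3/2$ on $[0,1]$ and $h(s)=s$ for $s\ge2$. Then $h'\ge0$ and $h-sh'\ge0$. Let $\psi$ be $(\rho\,h(|y|/\rho))^{-d}$ times a standard radial cutoff that equals $1$ on $B_{R/2}$ and is supported in $B_R$. On $B_{R/2}$ we have $\psi^*\ge0$ and $\partial_r\psi\le0$. Moreover, $\psi=|y|^{-d}$ for $2\rho\le|y|\le R/2$.

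Let $\bar u_r$ be the mean of $u$ on $B_r$. Define
$$
w=\begin{cases}
\bar u_{4\rho}+\chi(u-\bar u_{4\rho})&\text{in }B_{4\rho},\\
u&\text{in }B_{R/4}\setminus B_{4\rho},\\
\bar u_R+\tilde\chi(u-\bar u_R)&\text{outside }B_{R/4}.
\end{cases}
$$
Here $\chi,\tilde\chi$ are standard cutoffs with values in $[0,1]$, such that $\chi=0$ in $B_{3\rho}$, $\chi=1$ outside $B_{4\rho}$, $\tilde\chi=1$ in $B_{R/4}$ and $\tilde\chi=0$ outside $B_{R/3}$.

The part of the integrand of \eqref{S} that is quadratic in $\nabla^mw$ is
$$
\Pi(w)=\tfrac12\psi^*|\nabla^mw|^2-m|y|\,\partial_r\psi\,|\partial_r\nabla^{m-1}w|^2 .
$$
It is nonnegative in $B_{4\rho}$ and at least $c\rho^{-d}|\nabla^mw|^2$ in $B_\rho$. Every other term is a product of $\nabla^mw$ with some $\nabla^kw$, $1\le k<m$. By Poincar\'e's inequality, the contribution of $B_{4\rho}$ to $S_\psi(u)-S_\psi(w)$ is therefore at least
$$
\int_{B_{4\rho}}(1-\chi^2)\Pi(u)-C\sqrt{E(4\rho)\lambda(4\rho)}\ge cK\eps-C\eps .
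$$
The contribution of $B_R\setminus B_{R/4}$ is at least $-CE(R)\ge-C\eps$. Since $S_\psi(u)=0$, we get
\begin{equation}\label{upper}
S_\psi(w)\le(C-cK)\eps .
\end{equation}

{\it Step 2. The error in Lemma \ref{L21}.} Let $V=y\cdot\nabla w$ and $J_i(r)=r^{-d}\int V\Delta^m\psi_{i,r}$. Then $J_i=0$ outside $[3\rho,R]$, and $|J_i|^2\le C\eta\eps$ on $[3\rho,8\rho]\cup[R/4,R]$.

Let $8\rho\le r\le R/4$. Then $w=u$ on $B_r\setminus B_{r/2}$, and integration by parts gives $J_i(r)=-r^{-d}T(\psi_{i,r}^*)$. Put
$$
D(r)=\sum_{k=0}^{m-1}r^{2k-n}\int_{B_r\setminus B_{r/2}}|\nabla^kV|^2\le CK\eps .
$$
We use stationarity a second time. From $S_{\psi_{i,r}}(u)=0$ we obtain
$$
r^{-d}\Big|\int e\,\psi^*_{i,r}\Big|\le C\sqrt{K\eps D(r)} .
$$
Let $\kappa$ attain the minimum defining $\beta(r)$. Testing with a nonnegative cutoff equal to $1$ on $B_{r/2}$ gives
$$
|\kappa|\eps\le|\kappa|\theta(r/2)\le C(g(r)+\beta(r))\le C(\sqrt{\eta\eps}+\beta(r)).
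$$
Consequently,
$$
|J_i(r)|\le C\beta(r)+C|\kappa|\sqrt{K\eps D(r)}\le CK\beta(r)+C\sqrt{K\eta D(r)} .
$$

{\it Step 3. Conclusion.} We have $\int_{8\rho}^{R/4}D(r)\,dr/r\le C\|V\|_{H^{m-1}}^2$, the norm being taken on the cylinder. So Lemma \ref{L21} and \eqref{upper} give
$$
(c-CK\eta)\|V\|^2_{H^{m-1}}+(cK-C)\eps\le CK^2\int_\rho^R\beta(r)^2\frac{dr}r .
$$
It remains to fix $K$ large and then $\eta$ small.
\end{proof}

The hypothesis on $\lambda$ follows from the equation. Let $\pi$ be the nearest point projection onto $N$. Fix a smooth compactly supported map $P$ from $\R^L$ to the symmetric matrices such that, for $z$ near $N$, $P(z)$ is the orthogonal projection onto $T_{\pi(z)}N$.

\begin{lemma}\label{L22}
There is $C_0$ such that the following holds for every $\eta'>0$ and all sufficiently small $\eps'>0$, depending on $\eta'$. Let $u$ be weakly polyharmonic in $B_1(x)$ and $0<\rho\le1$. If $\lambda(x,1)\le\eps'$ and $\theta(x,r)\le\eps'$ for $\rho\le r\le1$, then
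$$
\lambda(x,r)\le C_0\lambda(x,1)+\eta'\eps'\qquad\text{for }\rho\le r\le1 .
$$
\end{lemma}

\begin{proof}
By interior estimates there is $\gamma\in(0,1)$ such that $\lambda(0,\gamma)\le\frac12\lambda(0,1)$ for all solutions of $\Delta^mv=0$ in $B_1$. Fix $0<\eta''\le1/2$. We claim that, for small $\eps'$, every weakly polyharmonic map with $E(0,1)\le2\eps'$ satisfies
\begin{equation}\label{step}
\lambda(0,\gamma)\le\tfrac12\lambda(0,1)+\eta''\eps' .
\end{equation}
Suppose that maps $u^i$ with means $\bar u^i$ violate this, with $\eps'=\eps_i\to0$. Along a subsequence, $\bar u^i\to z\in N$, and $v^i=(u^i-\bar u^i)/\sqrt{\eps_i}$ converges to some $v$, weakly in $W^{m,2}(B_1)$ and strongly in $W^{m-1,2}(B_1)$. Also $P(u^i)\to P(z)$ strongly in $W^{m,2}(B_1)$. Testing \eqref{weak} with $P(u^i)\phi$, $\phi\in C_c^\infty$, gives $\Delta^mP(z)v=0$. From $P(u^i)\nabla v^i=\nabla v^i$ we get $P(z)\nabla v=\nabla v$. Hence $\Delta^mv=0$, which contradicts the choice of $\gamma$.

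Iterating \eqref{step} gives $\lambda(x,\gamma^k)\le\min\{\eps',\lambda(x,1)+2\eta''\eps'\}$ as long as $\gamma^k\ge\rho$. The lemma follows with $C_0=\gamma^{-n}$.
\end{proof}

\begin{corollary}\label{C21}
There are $K_1>1$ and $\eps_1>0$ with the following property. Let $u$ be stationary in $B_1(x)$ with $E(x,1)\le\eps\le\eps_1$. Define
$$
\rho(x):=\sup\{r\in(0,1]:\theta(x,r)\ge K_1\eps\},\qquad\sup\emptyset:=0.
$$
\begin{itemize}
\item[(1)] $E(x,r)\le2K_1\eps$ for $\rho(x)<r\le1$.
\item[(2)] If $\rho(x)>0$, then $\theta(x,\rho(x))=K_1\eps$, and there is $R(x)\in(\rho(x),1)$ such that
$$
\theta(x,r)\ge\eps\quad\text{on }[\rho(x),R(x)],\qquad\int_{\rho(x)}^{R(x)}\beta(x,r)^2\frac{dr}r\ge c\eps .
$$
\end{itemize}
\end{corollary}

\begin{proof}
Let $C_1=2C_0/\eta$ and $K_1=KC_1$. Lemma \ref{L22} with $\eps'=K_1\eps$ and $\eta'=\eta/(2K)$ gives $\lambda(x,r)\le\eta C_1\eps$ for $\rho(x)<r\le1$. This proves (1). For (2), let $R(x)$ be the smallest $r>\rho(x)$ with $\theta(x,r)=C_1\eps$, and apply Proposition \ref{P21} with $C_1\eps$ in place of $\eps$.
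\end{proof}

\section{Moving frame and crucial lemmas}

Stationarity is not used in this section. We fix $\Lambda=1000n$ and assume that $u$ is weakly polyharmonic in $B_\Lambda$ with
\begin{equation}\label{small}
\sum_{k=1}^m\int_{B_\Lambda}|\nabla^ku|^2\le\eps\le1 .
\end{equation}
Let $X_i=[-40+4i,\,40-4i)^n$ for $0\le i\le5$. The letters $Q,Q',Q_1$ denote half-open dyadic cubes in $X_0$ of side at most $1$. We write $\ell=2^{-j}$ for the side of $Q$ and $\ell'$ for that of $Q'$. The centre of $Q$ is $x_Q$, and $kQ$ is the concentric cube of side $k\ell$. A cube called $Q_1$ always has the same side as $Q$. A family of cubes is \emph{upward closed} if it contains all ancestors, of side at most $1$, of its members. We use the norms
$$
\|f\|_Q:=\sum_{k=0}^{2m}\ell^k\sup_{3Q}|\nabla^kf| .
$$
The numbers $g_Q$ and $\beta_Q$ are defined like $g$ and $\beta$, with $r=\ell$ and test functions $\psi\in C_c^\infty(3Q)$, $\|\psi\|_Q\le1$. For each generation we fix a smooth partition of unity $\{\chi_Q\}$ with $\chi_Q\in C_c^\infty(3Q)$ and $\|\chi_Q\|_Q\le C$.

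Let $\Gamma$ be the fundamental solution of $\Delta^m$ that is homogeneous of degree $-d$, and let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. Then $\varphi=\Delta^m((1-\chi)\Gamma)$ lies in $C_c^\infty(B_1)$ and has integral $1$. Put $u_j=2^{jn}\varphi(2^j\cdot)*u$ and $v_j=u_{j+1}-u_j$. With $\vartheta=(\chi-\chi(2\cdot))\Gamma\in C_c^\infty(B_1)$ we have
\begin{equation}\label{vj}
v_j=2^{jd}\vartheta(2^j\cdot)*\Delta^mu .
\end{equation}
Define
$$
a_Q:=\sum_{k=0}^{2m}\ell^k\sup_{5Q}|\nabla^kv_j|,\qquad
s_Q:=\sum_{Q'\subseteq Q}\frac{\ell'}{\ell}\,\ell'^d a_{Q'}^2,\qquad
\alpha:=\sum_{k=1}^{2m}\sup_{X_0}|\nabla^ku_0| .
$$
The quantity whose decay we shall prove is
\begin{equation}\label{Y}
Y=Y(u):=\alpha^2+\sum_{Q\subset X_0}a_Q^2s_Q .
\end{equation}
By \eqref{vj} and the partition of unity,
\begin{equation}\label{ag}
a_Q\le C\sum_{Q_1\subset9Q}g_{Q_1}\qquad\text{for }Q\subset X_1 .
\end{equation}

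We also need notation for the quadratic terms. Let $b_Q=a_Q+\alpha$ if $\ell=1$, and $b_Q=a_Q$ otherwise. Put
$$
A^{(k)}_Q:=\sum_{Q'\supseteq Q}(\ell/\ell')^kb_{Q'},\qquad A_Q:=A_Q^{(1)},\qquad p_Q:=b_QA_Q,
$$
and, for $Q\subset X_1$,
$$
q_Q:=\sum_{Q'\supseteq Q}(\ell/\ell')^{2m}p_{Q'}+\sum_{Q'\subset3Q,\ \ell'\le\ell}(\ell'/\ell)^{n-1}p_{Q'} .
$$
Since $u$ is bounded, $b_Q\le A_Q\le C$. Since $u_j=u_0+v_0+\dots+v_{j-1}$,
\begin{equation}\label{low}
\ell^k\sup_{5Q}|\nabla^ku_j|\le A_Q^{(k)}\le A_Q\qquad\text{if }1\le k\le2m,\ 5Q\subset X_0 .
\end{equation}

\begin{lemma}\label{L31}
\begin{itemize}
\item[(1)] Every family $\cF$ of cubes satisfies $\sum_{\cF}\ell^da_Q^2\le C\int_{\bigcup_{\cF}7Q}e$. In particular, $Y\le C\eps$.
\item[(2)] If $\cF$ is upward closed, then $\sum_\cF\ell^dp_Q^2\le C\sum_\cF a_Q^2s_Q+C\eps\alpha^2$.
\item[(3)] We have $\sum_{Q\subset X_1}\ell^dq_Q^2\le CY$. More precisely,
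\begin{equation}\label{qp}
\ell^dq_Q^2\le C\sum_{Q'\supseteq Q}(\ell/\ell')^{n+1}\ell'^dp_{Q'}^2+C\sum_{Q'\subset3Q,\ \ell'\le\ell}(\ell'/\ell)\,\ell'^dp_{Q'}^2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(1) By Sobolev's inequality, $\ell^da_Q^2\le C\sum_{k\le2m+n}\int_{5Q}|2^{j(m-k)}\nabla^kv_j|^2$. By \eqref{vj}, $2^{j(m-k)}\nabla^kv_j=2^{jn}\zeta_k(2^j\cdot)*\nabla^mu$, where $\zeta_k\in C_c^\infty(B_1)$ has mean zero. On $5Q$ only the values of $\nabla^mu$ in $7Q$ matter. The estimate now follows from Plancherel's theorem, since $\sum_j|\hat\zeta_k(2^{-j}\xi)|^2\le C$.

(2) The Cauchy--Schwarz inequality gives $A_Q^2\le2\sum_{Q'\supseteq Q}(\ell/\ell')b_{Q'}^2$. Hence
$$
\sum_{Q\in\cF}\ell^dp_Q^2\le2\sum_{Q'\in\cF}b_{Q'}^2\sum_{Q\subseteq Q'}(\ell/\ell')\ell^db_Q^2 .
$$
If $\ell'<1$, the term indexed by $Q'$ is $a_{Q'}^2s_{Q'}$. If $\ell'=1$, it is at most $4(a_{Q'}^2+\alpha^2)(s_{Q'}+\alpha^2)\le4a_{Q'}^2s_{Q'}+C\eps\alpha^2$.

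(3) The square of the first sum in $q_Q$ is at most $2\sum(\ell/\ell')^{4m-1}p_{Q'}^2$. The square of the second is at most $C\sum(\ell'/\ell)^{n-3}p_{Q'}^2$. Since $d+4m-1\ge n+1$ and $n-3-d\ge1$, this gives \eqref{qp}. Now sum over $Q$ and use (2).
\end{proof}

For $Q\subset X_1$, let $z_Q\in N$ be a point nearest to $u_j(x_Q)$, and put $P_Q=P(z_Q)$. Let $o_Q$ be the mean of $|u-u_j|$ over $3Q$, and set
$$
\omega_Q:=o_Q+\min_{Q_1\subset3Q}A_{Q_1},\qquad h_Q:=o_Q+\ell^{2m}\sup_{3Q}|\nabla^{2m}u_j| .
$$
Since $3Q\subset5Q_1$ for all $Q_1\subset3Q$, \eqref{low} gives
\begin{equation}\label{omega}
\|u_j-z_Q\|_Q\le C\omega_Q,\qquad\|v_j\|_Q\le\min\{a_Q,\omega_Q\},\qquad h_Q\le\omega_Q\le C.
\end{equation}
For a matrix-valued test function we write $T(\Psi)=\int(\Delta^m\Psi)^\top u\in\R^L$. The next lemma says that the normal part of $\Delta^mu$ is quadratically small.

\begin{lemma}\label{L32}
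Let $Q\subset X_1$ and $\Psi\in C_c^\infty(3Q,\R^{L\times L})$. If $\|\Psi\|_Q\le M$ and $\|P_Q\Psi\|_Q\le M\omega_Q$, then $|T(\Psi)|\le CM\ell^dq_Q$.
\end{lemma}

\begin{proof}
We first record three bounds. If $2\le\nu\le2m$, $k_i\ge1$ and $k_1+\dots+k_\nu\ge2m$, then
\begin{equation}\label{b1}
A_Q^{(k_1)}\cdots A_Q^{(k_\nu)}\le\nu\sum_{Q'\supseteq Q}(\ell/\ell')^{2m}b_{Q'}A_{Q'}^{\nu-1}\le Cq_Q .
\end{equation}
To see this, expand the product and let $Q'$ be the smallest cube in each term. Next, $|u-u_j|^2\le2\sum_{k\ge j}2^{k-j}|v_k|^2$ and $a_{Q'}^2\le p_{Q'}$, so
\begin{equation}\label{b2}
\ell^{-n}\int_{3Q}|u-u_j|^2\le Cq_Q .
\end{equation}
Finally, $A_{Q_1}\le(\ell/\ell')A_{Q'}$ for $Q'\subseteq Q_1$, so
\begin{equation}\label{b3}
o_Q\min_{Q_1\subset3Q}A_{Q_1}\le\sum_{Q'\subset3Q,\ \ell'\le\ell}(\ell'/\ell)^{n-1}a_{Q'}A_{Q'}\le q_Q .
\end{equation}
Together with \eqref{low}, these three bounds give $\omega_Qh_Q\le Cq_Q$.

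Choose $\Theta\in C_c^\infty(\R^L,\R^L)$ with $\Theta(z)=z-\pi(z)$ near $N$. Then $\Theta(u)=0$ and $D\Theta(z_Q)=I-P_Q$. On $3Q$, Taylor's formula, the chain rule and \eqref{b1} give
\begin{align*}
(I-P_Q)(u-u_j)&=-\Theta(u_j)+O(\omega_Q|u-u_j|+|u-u_j|^2),\\
(I-P_Q)\Delta^mu_j&=\Delta^m[\Theta(u_j)]+O\big(\ell^{-2m}(\omega_Qh_Q+q_Q)\big).
\end{align*}
Let $\psi\in C_c^\infty(3Q)$ be scalar. Multiply the first line by $\Delta^m\psi$ and the second by $\psi$, integrate, and add. The terms containing $\Theta$ cancel, and we obtain
$$
|(I-P_Q)T(\psi)|\le C\ell^dq_Q\|\psi\|_Q .
$$
Splitting $u=u_j+(u-u_j)$ also gives $|T(\psi)|\le C\ell^dh_Q\|\psi\|_Q$. We apply the first bound to $(I-P_Q)\Psi$ and the second to $P_Q\Psi$.
\end{proof}

We now define the frame. Let $P_j=P(u_j)$ and
$$
U_0=I,\qquad U_{j+1}=\exp(P_{j+1}P_j-P_jP_{j+1})\,U_j .
$$
The exponent is antisymmetric, so $U_j$ is orthogonal at every point, even where $u_j$ is far from $N$.

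\begin{lemma}\label{L33}
There are vectors $c_Q\in\R^L$, $Q\subset X_1$, with $|c_Q|\le C\ell^da_Qq_Q$, such that the following holds. If $Q\subset X_2$, $\psi\in C_c^\infty(3Q)$ and $\|\psi\|_Q\le1$, then
\begin{equation}\label{rep}
\Big|U_j(x_Q)^\top T(\psi)-\sum_{\ell'\le\ell}\psi(x_{Q'})c_{Q'}\Big|
\le C\ell^dq_Q+C\sum_{Q'\subset5Q,\ \ell'\le\ell}\frac{\ell'}\ell\,\ell'^da_{Q'}q_{Q'} .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. Derivatives of the frame.} Let $Q^i$ be the ancestor of $Q$ of side $2^{-i}$, $i<j$. By the Leibniz rule and orthogonality, on $5Q$ we have
$$
|\nabla^kU_{i+1}|\le|\nabla^kU_i|+Ca_{Q^i}\sum_{\nu=1}^k2^{i\nu}|\nabla^{k-\nu}U_i| .
$$
Summation over $i$ and induction on $k$ give $\ell^k\sup_{5Q}|\nabla^kU_j|\le CA_Q$ for $1\le k\le2m$. Applying this to each $Q_1\subset3Q$, we get
\begin{equation}\label{U}
\|U_j-U_j(x_Q)\|_Q\le C\omega_Q\qquad\text{for }Q\subset X_1 .
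\end{equation}

{\it Step 2. The increments are almost normal.} Put $\Phi_j=P_jU_j$, $\Xi_j=\Phi_{j+1}-\Phi_j$ and $H=P_{j+1}-P_j$. Let $Q\subset X_1$. In the norm $\|\cdot\|_Q$, \eqref{omega} gives $P_j=P_Q+O(\omega_Q)$ and $H=DP(z_Q)v_j+O(a_Q\omega_Q)$. Expanding the exponential, we find
$$
\Xi_j=(H+P_QHP_Q-P_QH)U_j+O(a_Q\omega_Q).
$$
Hence $P_Q\Xi_j=P_QHP_QU_j+O(a_Q\omega_Q)$. Differentiating $P^2=P$ at $z_Q$ shows that $P_Q(DP(z_Q)v_j)P_Q=0$. Thus $\|\Xi_j\|_Q\le Ca_Q$ and $\|P_Q\Xi_j\|_Q\le Ca_Q\omega_Q$. By Lemma \ref{L32},
\begin{equation}\label{inc}
|T(\phi\,\Xi_j)|\le C\ell^da_Qq_Q\|\phi\|_Q\qquad\text{for scalar }\phi\in C_c^\infty(3Q).
\end{equation}
We set $c_Q=-T(\chi_Q\Xi_j)$.

\medskip
{\it Step 3. Use of the equation.} Let $Q$ and $\psi$ be as in the statement, and put $f_k=\psi\,\Xi_k$ for $k\ge j$. By Step 2 and Lemma \ref{L31}(1),
$$
\|f_k\|_{L^2}+2^{-2mk}\|\nabla^{2m}f_k\|_{L^2}\le2^{-mk}\gamma_k,\qquad\text{where }\sum_k\gamma_k^2<\infty .
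$$
Integration by parts gives $|\int\nabla^mf_k\cdot\nabla^mf_{k'}|\le C2^{-m|k-k'|}\gamma_k\gamma_{k'}$. So $\psi\Phi_k$ converges in $W^{m,2}$. Also, $U_k$ converges in $L^2(3Q)$ to some $U_\infty$, because its increments are $O(2^{-mk})$ in that norm. The limit of $\psi\Phi_k$ is therefore $\psi P(u)U_\infty$, whose columns are bounded and tangent to $N$ along $u$. By \eqref{weak}, $T(\psi\Phi_k)\to0$. Consequently,
$$
T(\psi\Phi_j)=-\sum_{k\ge j}\ \sum_{Q'\subset5Q,\ \ell'=2^{-k}}T(\psi\chi_{Q'}\Xi_k).
$$
We have $\|(\psi-\psi(x_{Q'}))\chi_{Q'}\|_{Q'}\le C\ell'/\ell$. So, by \eqref{inc}, the right side differs from $\sum_{\ell'\le\ell}\psi(x_{Q'})c_{Q'}$ by at most the last term in \eqref{rep}. All these series converge absolutely by Lemma \ref{L31}.

Finally, by \eqref{omega} and \eqref{U}, Lemma \ref{L32} applies to $\Psi=\psi(\Phi_j-U_j(x_Q))$ with $M=C$. This gives $|T(\psi\Phi_j)-U_j(x_Q)^\top T(\psi)|\le C\ell^dq_Q$.
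\end{proof}

Call a cube $Q$ \emph{$\delta$-light} if $\int_{100Q}e\le\delta\ell^d$. The second part of the next lemma is the bound for the error in the monotonicity formula.

\begin{lemma}\label{L34}
\begin{itemize}
\item[(1)] For every $\delta>0$, the sum of $a_Q^2s_Q$ over all $\delta$-light cubes $Q\subset X_3$ is at most $C\delta Y$.
\item[(2)] Let $M\ge1$, and let $\cG$ be a family of $M\eps$-light cubes in $X_2$ with $\int_{3Q}e\ge\eps\ell^d/M$. Then
$$\sum_\cG\ell^d\beta_Q^2\le C_M\,\eps Y+C\sum_\cG\ell^dq_Q^2 .$$
\item[(3)] If $Q\subset X_2$ has side $1$, then $g_Q^2\le C\eps Y+Cq_Q^2$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1. A measure and two densities.} On $\R^n\times[0,1]$, with points $(y,s)$, consider the finite measure
$$
\mu=(\mathbf 1_{B_\Lambda}e\,dy)\otimes\delta_0+\sum_{Q\subset X_1}\ell^da_Q^2\,\delta_{(x_Q,\ell)} .
$$
Let $G$ be the indicator function of $\{s=0\}$. Let $F=c_Q/(\ell^da_Q^2)$ at each atom $(x_Q,\ell)$, and $F=0$ elsewhere. Note that $c_Q=0$ when $a_Q=0$. By Lemmas \ref{L33} and \ref{L31}(3),
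\begin{equation}\label{F}
\int|F|^2d\mu\le CY .
\end{equation}

We use the $2^n$ shifted dyadic grids, which consist of the cubes $2^{-k}([0,1)^n+z+(-1)^k\varsigma)$, $k\in\mathbb Z$, $z\in\mathbb Z^n$, with $\varsigma\in\{0,\frac13\}^n$ fixed. For each $Q\subset X_2$, one of these grids contains a cube $I=I(Q)\supset9Q$ of side $32\ell$. Each $I$ arises from a bounded number of cubes $Q$. If $I$ has side $2^{5-j}$, put $\hat I=I\times[0,2^{-j}]$. Let $f_I$ be the $\mu$-mean of $f$ on $\hat I$, with $f_I=0$ if $\mu(\hat I)=0$. Define
$$
m_Q:=\ell^{-d}\mu(\hat I(Q)),\qquad\sigma_Q:=\sum_{Q'\subset5Q,\ \ell'\le\ell}(\ell'/\ell)^2\ell'^dq_{Q'}^2 .
$$
By Lemma \ref{L31},
\begin{equation}\label{msig}
m_Q\le C\ell^{-d}\int_{80Q}e,\qquad\sum_{Q\subset X_2}\sigma_Q\le CY .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{rep} implies
\begin{equation}\label{rep2}
\Big|U_j(x_Q)^\top T(\psi)-\int_{\hat I}\psi F\,d\mu\Big|\le C\ell^dq_Q+C(\ell^dm_Q\sigma_Q)^{1/2}.
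\end{equation}
In particular,
\begin{equation}\label{gQ}
g_Q^2\le C\big(m_Q^2(|F|_I)^2+q_Q^2+m_Q\ell^{-d}\sigma_Q\big).
\end{equation}
Since $\mu(\hat I)(|F|_I)^2\le\int|F|^2d\mu$, this proves (3).

\medskip
{\it Step 2. Proof of (1).} We use the dyadic Carleson embedding theorem, a consequence of Doob's maximal inequality that holds for any measure. Suppose that numbers $w_I\ge0$ satisfy $\sum_{I\subseteq J}w_I\le2\mu(\hat J)$ for all $J$ in one grid. Then
\begin{equation}\label{Car}
\sum_Iw_I(|F|_I)^2\le8\int|F|^2d\mu .
\end{equation}
The numbers $w_I=2^j\int_{\hat I}s\,d\mu$, where $I$ has side $2^{5-j}$, satisfy this hypothesis.

For $\delta>1$, (1) is immediate from \eqref{Y}. Let $\delta\le1$, let $Q\subset X_3$ be $\delta$-light, and let $Q_1\subset9Q$. Then $m_{Q_1}\le C\delta$ and $Q\subset I(Q_1)$. Hence $s_Q\le w_{I(Q_1)}\le C\delta\ell^d$. By \eqref{ag} and \eqref{gQ},
$$
a_Q^2s_Q\le C\sum_{Q_1\subset9Q}\Big(\delta^2w_{I(Q_1)}(|F|_{I(Q_1)})^2+\delta\ell^dq_{Q_1}^2+\delta^2\sigma_{Q_1}\Big).
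$$
Now (1) follows from \eqref{Car}, \eqref{F}, \eqref{msig} and Lemma \ref{L31}(3).

\medskip
{\it Step 3. Proof of (2).} Fix a grid. For $k\ge0$, let $\mathbb E_kf$ equal $f_I$ on each box $\hat I$ of height $2^{-k}$, and equal $f$ on $\{s>2^{-k}\}$. These are the conditional expectations for an increasing sequence of $\sigma$-algebras that generates the Borel sets. So the differences $\mathbb D_kf=\mathbb E_{k+1}f-\mathbb E_kf$ are orthogonal in $L^2(\mu)$, and $f-f_I=\sum_{k\ge j}\mathbb D_kf$ on a box $\hat I$ of height $2^{-j}$. For such a box put
$$
W_I(f):=\sum_{k\ge j}2^{j-k}\int_{\hat I}|\mathbb D_kf|^2d\mu .
$$
By orthogonality, $\sum_{I\subseteq J}W_I(f)\le2\int_{\hat J}|f|^2d\mu$. In particular, \eqref{Car} applies to $w_I=W_I(G)$. Therefore
\begin{equation}\label{mart}
\sum_I\big(W_I(F)+|F_I|^2W_I(G)\big)\le CY .
\end{equation}

Let $Q\in\cG$ and $I=I(Q)$, and let $\psi$ be as in Lemma \ref{L33}. On each box of height $2^{-k}$, the function $\mathbb D_kf$ has mean zero and $\psi$ oscillates by at most $C2^{j-k}$. Hence
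\begin{equation}\label{osc}
\Big|\int_{\hat I}\psi(f-f_I)\,d\mu\Big|\le C\sum_{k\ge j}2^{j-k}\int_{\hat I}|\mathbb D_kf|\,d\mu\le C\big(\ell^dm_QW_I(f)\big)^{1/2}.
\end{equation}
The hypotheses give $m_Q\le CM\eps$ and $G_I\ge c/M^2$. Moreover,
$$
\int_{\hat I}\psi F\,d\mu-\frac{F_I}{G_I}\int e\psi
=\int_{\hat I}\psi(F-F_I)\,d\mu-\frac{F_I}{G_I}\int_{\hat I}\psi(G-G_I)\,d\mu .
$$
We take $\kappa=U_j(x_Q)F_I/G_I$ in the definition of $\beta_Q$. Then \eqref{rep2} and \eqref{osc} give
$$
\ell^d\beta_Q^2\le C_M\,\eps\big(W_I(F)+|F_I|^2W_I(G)+\sigma_Q\big)+C\ell^dq_Q^2 .
$$
Summing over $\cG$ and using \eqref{mart} and \eqref{msig}, we obtain (2).
\end{proof}

\section{Stationary maps}

This section contains the proofs of Theorems \ref{T1} and \ref{T2}. We first combine Sects. 2 and 3 into a decay estimate.

\begin{proposition}\label{P41}
There is $\eps_2>0$ such that, if $u$ is stationary in $B_\Lambda$ and \eqref{small} holds with $\eps\le\eps_2$, then
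$$
Y\big(u(\cdot/2)\big)\le\tfrac12Y(u)\qquad\text{and}\qquad g(0,1)^2\le Y(u).
$$
\end{proposition}

\begin{proof}
For $x\in X_4$ we have $E(x,1)\le\eps$, so Corollary \ref{C21} defines $\rho(x)\in[0,1)$. By its definition and \eqref{small},
\begin{equation}\label{dens}
\int_{B_r(x)\cap B_\Lambda}e\le K_1\eps r^d\qquad\text{for all }r\ge\rho(x).
\end{equation}
Let $\cF$ be the family of cubes $Q\subset X_4$ that contain a point $x$ with $\rho(x)\le\ell$. It is upward closed and contains all unit cubes of $X_4$. Put $\tau=\eps^{1/(d+1)}$.

\medskip
{\it Step 1. The cubes in $\cF$.} For an integer $J\ge0$, let $\cF_J$ consist of all $Q'$ such that $Q'\subset3Q$ and $2^{-J}\ell\le\ell'\le\ell$ for some $Q\in\cF$. This family is upward closed and contains $\cF$. Its cubes lie in $X_3$, and they are $C2^{Jd}\eps$-light by \eqref{dens}. Lemmas \ref{L34}(1) and \ref{L31}(2) give
$$
\sum_{\cF_J}\big(a_Q^2s_Q+\ell^dp_Q^2\big)\le C2^{Jd}\eps Y .
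$$
Now sum \eqref{qp} over $Q\in\cF$. The terms with $\ell'\ge2^{-J}\ell$ involve only cubes $Q'\in\cF_J$. The other terms contribute at most $C2^{-J}Y$. Choosing $2^{-J}$ comparable to $\tau$, we get
\begin{equation}\label{good}
\sum_{\cF}\big(a_Q^2s_Q+\ell^dq_Q^2\big)\le C\tau Y .
\end{equation}

{\it Step 2. The balls where the energy concentrates.} Apply Vitali's covering lemma to the balls $B_{\rho(x)}(x)$ with $x\in X_4$ and $\rho(x)>0$. It gives at most countably many disjoint balls $B^i=B_{\rho_i}(x_i)$, $\rho_i=\rho(x_i)$, such that each ball of the family lies in some $5B^i$.

Let $\cG_i$ be the set of cubes $Q\ni x_i$ for which $(\ell/2,\ell]$ meets $[\rho_i,R(x_i)]$, and let $\cG=\bigcup_i\cG_i\subset\cF$. For $Q\in\cG_i$ and $r\in(\ell/2,\ell]$ we have $B_r(x_i)\subset3Q$ and $\beta(x_i,r)\le C\beta_Q$. By Corollary \ref{C21}(2),
\begin{equation}\label{cost}
c\eps\le\sum_{Q\in\cG_i}\beta_Q^2,\qquad\text{and}\qquad\int_{3Q}e\ge2^{-d}\eps\ell^d\quad\text{for }Q\in\cG .
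\end{equation}
For a fixed $Q\in\cG$, the balls $B^i$ with $Q\in\cG_i$ are disjoint and lie in $3Q$. Each of them carries the energy $K_1\eps\rho_i^d$. So, by \eqref{dens}, the sum of $\rho_i^d$ over these balls is at most $C\ell^d$. We multiply the first inequality of \eqref{cost} by $\rho_i^d$ and sum over $i$. Lemma \ref{L34}(2) and \eqref{good} then give
\begin{equation}\label{bad}
\eps\sum_i\rho_i^d\le C\sum_\cG\ell^d\beta_Q^2\le C\tau Y .
\end{equation}

{\it Step 3. Conclusion.} If $Q\subset X_4$ is not in $\cF$, then $\ell<\rho(x)$ for $x\in Q$. Hence $Q\subset5\sqrt n\,B^i$ for some $i$. By $a_Q\le C$, Lemma \ref{L31}(1), \eqref{dens} and \eqref{bad},
$$
\sum_{Q\subset X_4,\ Q\notin\cF}a_Q^2s_Q\le C\sum_i\sum_{Q\subset5\sqrt nB^i}\ell^da_Q^2\le C\eps\sum_i\rho_i^d\le C\tau Y .
$$
With \eqref{good}, this shows that $\sum_{Q\subset X_4}a_Q^2s_Q\le C\tau Y$.

By Lemma \ref{L34}(3) and \eqref{good}, $g_Q^2\le C\tau Y$ for all unit cubes $Q\subset X_4$. Thus $g(0,1)^2\le C\tau Y$, and by \eqref{ag}, $a_Q^2\le C\tau Y$ for all unit cubes $Q\subset X_5$. Since $X_5=\frac12X_0$ and $u_1=u_0+v_0$, rescaling gives
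$$
Y\big(u(\cdot/2)\big)\le\Big(\frac\alpha2+C\sqrt{\tau Y}\Big)^2+2^d\sum_{Q\subset X_5}a_Q^2s_Q\le\Big(\frac14+C\sqrt\tau\Big)Y .
$$
The proposition follows if $\eps_2$ is small.
\end{proof}

\noindent{\bf Proof of (1) in Theorem \ref{T1}.} By scaling we may assume that $E(0,2)\le\eps_0$. Then $E(x,1)\le2^n\eps_0$ for $x\in B_1$. Fix $\eps\in(0,\eps_1]$ with $2K_1\Lambda^n\eps\le\eps_2$, and require $2^n\eps_0\le\eps$. For $x\in B_1$, let $\rho(x)$ be given by Corollary \ref{C21} with this $\eps$, and put
$$
u^{(j)}(y)=u(x+2^{-j}y/\Lambda).
$$
By Corollary \ref{C21}(1), Proposition \ref{P41} applies to $u^{(j)}$ whenever $2^{-j}>\rho(x)$. By Lemma \ref{L31}(1), $Y(u^{(0)})\le C\eps_0$. Hence $g(x,2^{-j}/\Lambda)^2\le C2^{-j}\eps_0$ for these $j$. Using also $g^2\le C\lambda$ for $r\ge1/\Lambda$, we get
\begin{equation}\label{decay}
\beta(x,r)^2\le g(x,r)^2\le C\eps_0r\qquad\text{for }\rho(x)<r\le1 .
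\end{equation}
If $\rho(x)>0$, then Corollary \ref{C21}(2) and \eqref{decay} give $c\eps\le C\eps_0$. This is impossible when $\eps_0$ is small. So $\rho(x)=0$ for every $x\in B_1$. By \eqref{vj},
$$
|v_j(x)|+2^{-j}|\nabla v_j(x)|\le Cg(x,2^{-j})\le C2^{-j/2}\qquad\text{in }B_1 .
$$
Therefore $u=u_0+\sum_jv_j\in C^{0,1/2}(B_1)$. By Gastel and Scheven \cite{GS}, a H\"older continuous weakly polyharmonic map is smooth, in every dimension $n\ge2m$. This proves (1). \qed

\medskip
\noindent{\bf Proof of (2) in Theorem \ref{T1}.} Let $\Sigma$ be the set of points that have no neighbourhood in which $u$ is smooth. It is relatively closed. The function $f=\sum_{k=1}^m|\nabla^ku|^{2m/k}$ is locally integrable. By the standard density theorem, $r^{-d}\int_{B_r(x)}f\to0$ as $r\to0$ for $\mathcal H^d$-almost every $x$. H\"older's inequality gives
$$
E(x,r)\le C\sum_{k=1}^m\Big(r^{-d}\int_{B_r(x)}f\Big)^{k/m}.
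$$
By (1), no such point $x$ belongs to $\Sigma$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.} {\it Step 1. A zero of the damping gives a stationary map.} Assume that $d\ge2$ and $\cA(\xi,0)=0$ for some $\xi>0$. We identify $\R^2$ with $\mathbb C$, so that \eqref{spiral} reads $u=|y|^{i\xi}$. Then $\cL(\xi,0)$ is real, and $(-\Delta)^mu=\cL(\xi,0)|y|^{-2m}u$ is normal to $\mathbb S^1$. Thus $u$ is a smooth solution of \eqref{PM} away from $0$, and so it is stationary there. Also $|\nabla^ku|\le C_\xi|y|^{-k}$, so $u\in W^{m,2}_{loc}(\R^n)$.

Let $\zeta_r\in C_c^\infty(B_r)$ be a standard cutoff equal to $1$ near $0$. For $\Phi$ as in \eqref{weak}, $\zeta_r\Phi$ is bounded in $W^{m,2}$ and tends weakly to $0$ as $r\to0$. Hence \eqref{weak} holds in $\R^n$. The derivative in \eqref{stat} along $\zeta_rX$ is bounded by
$$
C_X\sum_{k=1}^mr^{-k}\int_{B_r}|\nabla^mu||\nabla^{m+1-k}u|=O(r^{d-1}),
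$$
which tends to $0$. Hence \eqref{stat} holds in $\R^n$ as well.

\medskip
{\it Step 2. Existence of a zero.} Since $\cA(0,0)>0$, it is enough to find $\xi$ with $\cA(\xi,0)<0$. By \eqref{A0},
$$
\lim_{n\to\infty}n^{-m}\cA(\xi,0)={\rm Re}\prod_{j=1}^{m-1}(2j-i\xi).
$$
As $\xi$ runs from $0$ to $\infty$, the argument of the product decreases from $0$ to $-(m-1)\pi/2$. For $m\ge3$ its real part is therefore negative at some $\xi$. This gives $n_0(m)$.

For $m=3$, put $k=n-4$. Expanding \eqref{A0} gives
$$
\cA(\xi,0)=(n-6)\big[3\xi^4-(k^2-16k-12)\xi^2+8k(k+2)\big].
$$
If $n\ge31$, then $k\ge27$ and $k^2-16k-12\ge10(k+1)>\sqrt{96k(k+2)}$. So the bracket, as a polynomial in $\xi^2$, has two positive roots. \qed

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{An} G. Angelsberg, A monotonicity formula for stationary biharmonic maps, Math. Z. 252 (2006), 287--293.

\bibitem{AP} G. Angelsberg, D. Pumberger, A regularity result for polyharmonic maps with higher integrability, Ann. Global Anal. Geom. 35 (2009), 63--81.

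\bibitem{Be} F. Bethuel, On the singular set of stationary harmonic maps, Manuscripta Math. 78 (1993), 417--443.

\bibitem{Bl} S. Blatt, Monotonicity formulas for extrinsic triharmonic maps and the triharmonic Lane--Emden equation, J. Differential Equations 262 (2017), 5691--5734.

\bibitem{CWY} S.-Y. A. Chang, L. Wang, P. C. Yang, A regularity theory of biharmonic maps, Comm. Pure Appl. Math. 52 (1999), 1113--1137.

\bibitem{Ev} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, Arch. Rational Mech. Anal. 116 (1991), 101--113.

\bibitem{Ga} A. Gastel, Partial regularity of polyharmonic maps to targets of sufficiently simple topology, Z. Anal. Anwend. 35 (2016), 397--410.

\bibitem{GS} A. Gastel, C. Scheven, Regularity of polyharmonic maps in the critical dimension, Comm. Anal. Geom. 17 (2009), 185--226.

\bibitem{GSZ} P. Goldstein, P. Strzelecki, A. Zatorska-Goldstein, On polyharmonic maps into spheres in the critical dimension, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1387--1405.

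\bibitem{He} F. H\'elein, Harmonic Maps, Conservation Laws and Moving Frames, 2nd ed., Cambridge University Press, 2002.

\bibitem{LWZ} S. Luo, J. Wei, W. Zou, On the triharmonic Lane--Emden equation, arXiv:1607.04719.

\bibitem{Ri} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, Acta Math. 175 (1995), 197--226.

\bibitem{St} M. Struwe, Partial regularity for biharmonic maps, revisited, Calc. Var. Partial Differential Equations 33 (2008), 249--262.

\bibitem{Ta} T. Tao, Global regularity of wave maps I. Small critical Sobolev norm in high dimension, Internat. Math. Res. Notices 2001, no. 6, 299--328.

\bibitem{To} X. Tolsa, Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality, Proc. London Math. Soc. 98 (2009), 393--426.

\bibitem{Wa} C. Wang, Stationary biharmonic maps from $\R^m$ into a Riemannian manifold, Comm. Pure Appl. Math. 57 (2004), 419--444.

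\bibitem{YZ} H. Yang, W. Zou, Qualitative analysis for an elliptic system in the punctured space, arXiv preprint, November 2018.

\end{thebibliography}
\end{document}
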